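\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sK}{\mathsf K}
\newcommand{\bG}{\mathbf G}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\arctanh}{arctanh}
\DeclareMathOperator{\Law}{Law}
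\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks[2]
\title{Overlap structure of general mixed $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the limiting overlap array of mixed $p$-spin Ising models with arbitrary even and odd interactions, at every temperature and external field, without perturbing the Hamiltonian. The limit is the array of the Ruelle probability cascade of the Parisi measure, with independent signs when the model is even and the field is zero. The couplings need only be i.i.d.\ with a finite third moment. For Gaussian couplings, we show that violations of ultrametricity are exponentially unlikely, and we prove chaos in temperature and external field with an exponential bound.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

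Mixed $p$-spin models are the standard mean-field models of spin glasses. The quadratic case is the Sherrington--Kirkpatrick (SK) model \cite{SK}. Parisi's solution \cite{Parisi} gives a variational formula for their free energy, which was proved in \cite{Guerra,Tal06} for even interactions and in \cite{Pan14} in general. It also describes the Gibbs measure: overlaps between independent samples should be ultrametric, and their law should be the minimizer of the variational problem.

For a long time the second prediction was known at low temperature only for perturbed or generic models \cite{PanUM,PanBook}. Aronow and Lopatto \cite{AP} recently proved it for even mixtures with Gaussian couplings. Their proof uses convexity of the covariance on $[-1,1]$, and it leaves open the models with an odd interaction, such as the pure $3$-spin model. We prove the prediction for all mixtures, and for non-Gaussian couplings as well.

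The proof answers a second question. Talagrand proposed to derive ultrametricity and temperature chaos by showing that replicas constrained to violate them have strictly smaller free energy \cite[Section~15.7]{TalBook}. Physicists have argued that such a cost exists \cite{FPV,RC}; see \cite[Section~1]{Pan18} for an account of the problem. To our knowledge it has remained open even for the SK model. We show that the cost is positive in every mixed $p$-spin Ising model.

\subsection{Model and limiting objects}
Throughout,
\begin{equation}\label{eq:xi}
 \xi(q)=\sum_{p\ge2}b_p^2q^p\not\equiv0
 \quad\text{has radius of convergence greater than one},\qquad \kappa=\xi',
\end{equation}
with $b_p\ge0$. The couplings $J_{i_1\cdots i_p}$ are i.i.d.\ with mean zero, variance one and finite third absolute moment. For $x,x'\in[-1,1]^N$, put
\[
 H(x)=\sum_{p\ge2}\frac{b_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p\le N}J_{i_1\cdots i_p}x_{i_1}\cdots x_{i_p},
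 \qquad R(x,x')=\frac{x\cdot x'}N .
\]
This series and its termwise derivatives converge in $L^2$. With $R=R(x,x')$,
\begin{equation}\label{eq:cov}
\begin{gathered}
 \E H(x)H(x')=N\xi(R),\qquad \E\,\partial_iH(x)H(x')=\kappa(R)x_i',\\
 \E\,\partial_iH(x)\partial_jH(x')=\kappa(R)\delta_{ij}+N^{-1}\kappa'(R)x_i'x_j .
\end{gathered}
\end{equation}
Fix $h\in\R$. The Gibbs measure $G$ on $\{-1,1\}^N$ has weights $\mathcal Z_N^{-1}\exp(H(\sigma)+h\sum_i\sigma_i)$. Brackets $\langle\cdot\rangle$ denote averages over independent replicas $\sigma^1,\sigma^2,\ldots$ from $G$. We call the model \emph{symmetric} if $\xi$ is even and $h=0$, and set
\[
 R_{jl}=R(\sigma^j,\sigma^l),\qquad
 S_{jl}=\begin{cases}|R_{jl}|&\text{in the symmetric case},\\ R_{jl}&\text{otherwise}.\end{cases}
\]

For a probability measure on $[0,1]$ with distribution function $\alpha$, let $\Phi$ solve
\[
 \partial_q\Phi=-\tfrac12\kappa'(q)\bigl(\Phi_{xx}+\alpha(q)\Phi_x^2\bigr),\qquad \Phi(1,x)=\log(2\cosh x).
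\]
The functional $\Phi(0,h)-\frac12\int_0^1\alpha(q)q\,d\kappa(q)$ has a unique minimizer $\mu$, the \emph{Parisi measure} \cite{ACu}. Let $P$ be the minimum. For Gaussian couplings, $N^{-1}\E\log\mathcal Z_N\to P$ \cite{Pan14}; both sides are continuous in the coefficients, so this holds under \eqref{eq:xi}. From now on $\alpha$ and $\Phi$ refer to $\mu$, and
\[
 u=\Phi_x,\qquad V=\Phi_{xx},\qquad q_*=\min\supp\mu,\qquad A(q)=\int_q^1\alpha\,d\kappa .
\]
The \emph{Parisi diffusion} solves
\[
 dZ_q=\kappa'(q)\alpha(q)u(q,Z_q)\,dq+\sqrt{\kappa'(q)}\,dB_q,\qquad Z_0=h .
\]
Let $\mathcal U=(\mathcal U_{jl})_{j<l}$ be the overlap array of the Ruelle probability cascade (RPC) with $\mathcal U_{12}\sim\mu$; see \cite[Chapter~2]{PanBook}. Arrays carry the product topology.

\subsection{Identities, full array, and quenched law}
Given a subsequential limit in law of $(R_{jl})$ under $\E\langle\cdot\rangle$, let $\cR_n=\sigma(R_{jl}:j<l\le n)$. Our first result gives the Ghirlanda--Guerra identities \cite{GG} and the marginal.

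\begin{theorem}\label{thm:gg}
In every subsequential limit and for every $n\ge1$,
\[
 \Law(S_{1,n+1}\mid\cR_n)=\frac1n\mu+\frac1n\sum_{l=2}^n\delta_{S_{1l}}\quad\text{almost surely}.
\]
\end{theorem}

\begin{theorem}\label{thm:array}
If the model is not symmetric, $(R_{jl})_{j<l}$ converges in law under $\E\langle\cdot\rangle$ to $\mathcal U$. If it is symmetric, the limit is $(e_je_l\,\mathcal U_{jl})_{j<l}$, where the $e_j$ are independent fair signs, independent of $\mathcal U$.
\end{theorem}

Thus one odd interaction removes the signs, even at zero field. For even $\xi$ with $\sum_p2^pb_p^2<\infty$ and Gaussian couplings, these theorems and the next corollary are due to \cite{AP}.

\begin{corollary}\label{cor:quenched}
The conditional law of the overlap array given the couplings converges in distribution to the conditional law of the limiting array given the cascade. For continuous $\psi$, we have $\Var\langle\psi(S_{12})\rangle\to\frac13\Var_\mu\psi$.
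\end{corollary}

\subsection{Hierarchical geometry at the exponential scale}
Let $\sE=\{-1,1\}\times\R$, and define the local fields and their empirical law by
\[
 y_i(\sigma)=h+\partial_iH(\sigma),\qquad
 L_N=\frac1N\sum_{i=1}^N\delta_{(\sigma_i^a,\,y_i(\sigma^a))_{a\le n}}\in\cP(\sE^n).
\]
Let $\mathcal D_n$ be the set of symmetric $n\times n$ matrices with unit diagonal, entries in $[q_*,1]$, and $D_{ab}\ge\min(D_{ac},D_{cb})$. For $D\in\mathcal D_n$, run $n$ Parisi diffusions along a tree, so that $Z^a$ and $Z^b$ agree until time $D_{ab}$ and then continue independently. Given the paths, draw independent signs $\sigma^a$ with means $\tanh Z_1^a$. Let $\Lambda_D$ be the law of $(\sigma^a,Z_1^a)_{a\le n}$.

In the symmetric case we add to $\mathcal D_n$ all matrices $(e_ae_bD_{ab})$ with $e_a=\pm1$, and assign to them the law of $(e_a\sigma^a,e_aZ^a_1)_{a\le n}$. This is well defined because paths that split at time zero are independent and symmetric. In both cases $\mathcal D_n$ is compact and $D\mapsto\Lambda_D$ is weakly continuous.

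\begin{theorem}\label{thm:tree}
Suppose the couplings are Gaussian. For every $n$ and every open subset $U$ of $\R^{n\times n}\times\cP(\sE^n)$ containing $\{(D,\Lambda_D):D\in\mathcal D_n\}$, there are $c,C>0$ such that
\[
 \E\bigl\langle\one\{((R_{ab})_{a,b\le n},L_N)\notin U\}\bigr\rangle\le Ce^{-cN}.
\]
In particular, for every $\eps>0$ there are $c,C>0$ such that
\[
 \E\bigl\langle\one\{S_{12}\le\min(S_{13},S_{23})-\eps\}\bigr\rangle
 +\E\bigl\langle\one\{S_{12}\le q_*-\eps\}\bigr\rangle\le Ce^{-cN}.
\]
\end{theorem}

By Jensen's inequality, three replicas constrained to violate ultrametricity by $\eps$ have limiting free energy at most $3P-c$. Our argument uses compactness and gives no value for $c$.

\subsection{Temperature chaos}
For $\beta_a>0$ and $h_a\in\R$, let $G_a$ be the Gibbs measure with Hamiltonian $\beta_aH(\sigma)+h_a\sum_i\sigma_i$. The couplings are the same for all $a$.

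\begin{theorem}\label{thm:chaos}
Suppose the couplings are Gaussian and $(\beta_1,h_1)\ne(\beta_2,h_2)$. If $\xi$ is even, suppose also that $(\beta_1,h_1)\ne(\beta_2,-h_2)$. Let $r_*$ be the constant of Lemma~\ref{lem:fixed}, which is zero if $h_1h_2=0$. For every $\eps>0$ there are $c,C>0$ such that
\[
 \E\,(G_1\otimes G_2)\bigl(|R(\sigma^1,\sigma^2)-r_*|\ge\eps\bigr)\le Ce^{-cN}.
\]
\end{theorem}

In the excluded cases, $G_1$ and $G_2$ agree up to a global spin flip. Temperature chaos was known for generic even models \cite{Pan16}, and for the zero-field SK model and zero-field even mixtures satisfying a condition on the supports of the Parisi measures \cite{AP}. These results give no exponential bound. For non-Gaussian couplings, the probabilities in Theorems~\ref{thm:tree} and~\ref{thm:chaos} still tend to zero (Lemma~\ref{lem:lindeberg}).

\subsection{Proof ideas}

\subsubsection{Previous approaches}
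Differentiating the free energy in $b_p$ identifies one moment of the overlap and one family of Ghirlanda--Guerra identities. In generic models these suffice, and Panchenko's theorem \cite{PanUM} gives ultrametricity. Universality in that setting was studied in \cite{ACuniv}, and spin laws were described by branching Parisi diffusions in \cite{AJ}.

Aronow and Lopatto \cite{AP} obtain the joint law of two cavity magnetizations from a Guerra bound for coupled replicas. They then recover the identities by Gaussian integration by parts with exponential test functions. With odd interactions, the error in the coupled bound has no sign. Talagrand's positivity principle repairs this for one replica, but it does not control overlaps between different coordinates of two tuples.

\subsubsection{Ideas of the present proof}
We never interpolate for coupled replicas. Instead, we classify all limits of $L_N$ whose probability is not exponentially small. A subexponential change of measure makes such a limit typical. Panchenko's synchronization theorem \cite{Pan18} then represents it by an $n$-dimensional Parisi diffusion $X$, about which nothing is known at first.

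The tilted system contains many nearly equidistant copies of each coordinate at each level of its hierarchy. Subag \cite{Subag} and Chen, Panchenko and Subag \cite{CPS} showed how to bound the free energy of such families by one-replica estimates that are uniform in the barycenter. We use their decomposition and add a source depending on the local fields. It shows that at most sites the copies look like independent samples from the scalar Parisi transition. For a related use of \cite{CPS} at upper deviations of the free energy, see \cite{Pei}.

It follows that every coordinate of $X$ is a scalar Parisi diffusion in the common filtration. We compute one tail coefficient and one covariance in both descriptions. Their comparison shows that, if $\Delta$ is an increment of the covariance matrix of the noise and $M$ is the vector of magnetizations, then
\[
 \sum_{a,b}|\Delta_{ab}|\,\E\bigl(M^a-\sgn(\Delta_{ab})M^b\bigr)^2
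\]
is negligible. So two coordinates receive correlated noise only while they coincide up to sign. This gives Theorems~\ref{thm:tree} and~\ref{thm:chaos}.

The passage from Theorem~\ref{thm:tree} to Theorem~\ref{thm:gg} follows \cite[Section~6]{AP}. The two-field test function and the weighted exchange of replicas come from there, as does the idea of reading parameters from Gaussian tails.

\subsubsection{Outline of the proof}
Section~\ref{sec:diffusions} collects facts about Parisi diffusions. Section~\ref{sec:bands} proves the one-replica estimates. Section~\ref{sec:tilted} constructs the vector diffusion, and Section~\ref{sec:rigidity} shows that it branches along a tree. Section~\ref{sec:weights} treats general couplings and identifies the overlap law. The couplings are Gaussian in Sections~\ref{sec:bands}--\ref{sec:rigidity}.

\section{Parisi diffusions}\label{sec:diffusions}
In this section we recall the vector Parisi diffusion, compute its behavior under large exponential tilts, and prove two uniqueness statements.

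\subsection{Martingale identities}
Let $\sC$ be a nondecreasing Lipschitz path of positive semidefinite $n\times n$ matrices on $[s_0,s_1]$. Let $\gamma:[s_0,s_1]\to[0,1]$ be nondecreasing. Consider
\begin{equation}\label{eq:vector}
\begin{gathered}
 \partial_s\Psi+\tfrac12\tr(\sC'\nabla^2\Psi)+\tfrac12\gamma\,\nabla\Psi\cdot\sC'\nabla\Psi=0,\qquad
 \Psi(s_1,x)=\sum_a\log(2\cosh x_a),\\
 dX_s=\gamma\,\sC'\nabla\Psi(s,X_s)\,ds+dB_s,
\end{gathered}
\end{equation}
where $B$ is a Gaussian martingale with covariance rate $\sC'$. For step functions $\gamma$, the equation is solved by the Cole--Hopf recursion. The spatial derivatives of $\Psi$ of each positive order are bounded uniformly in $\gamma$, and $\Psi$ is Lipschitz in $\gamma\in L^1$. This defines $\Psi$ and $X$ for general $\gamma$, continuously in $\gamma$; see \cite{ACu,HBC}. The scalar objects correspond to $n=1$, $\sC=\kappa$, $\gamma=\alpha$. In that case $u(q,\cdot)$ is odd and $V>0$.

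Put $M_s=\nabla\Psi(s,X_s)$ and $\Gamma(s)=\E M_sM_s^{\mathsf T}$. It\^o's formula gives $dM=\nabla^2\Psi\,dB$ and, for $s\le s'$,
\begin{align}
 \E\nabla^2\Psi(s,X_s)&=\E\nabla^2\Psi(s',X_{s'})+\int_s^{s'}\gamma\,d\Gamma,\label{eq:hess}\\
 \E\bigl[(X^a_{s'}-X^a_s)M^a_{s'}\bigr]&=\sum_b\int_s^{s'}\bigl(\E\,\partial_a\partial_b\Psi(t,X_t)+\gamma(t)\Gamma_{ab}(t)\bigr)\,d\sC_{ab}(t).\label{eq:ito}
\end{align}
Started from $X_s=x$, the variable $X^a_{s_1}-x_a$ is the sum of a Gaussian variable and a bounded one. Since $\partial_a\Psi(s,x)=\E\tanh X^a_{s_1}$, the quantities $1\mp\partial_a\Psi$ are comparable to $1\mp\tanh x_a$. Hence
\begin{equation}\label{eq:logit}
 |\arctanh\partial_a\Psi(s,x)-x_a|\le C .
\end{equation}
By Girsanov's theorem, if $X_{s_0}$ is Gaussian with covariance $\sC(s_0)$, then the law of $X_s$ is equivalent to the Gaussian law with mean $\E X_{s_0}$ and covariance $\sC(s)$.

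The optimality conditions for the Parisi measure \cite{Chen17,JT} state that
\begin{equation}\label{eq:contact}
 \E u(q,Z_q)^2=q,\qquad \kappa'(q)\,\E V(q,Z_q)^2\le1\qquad(q\in\supp\mu).
\end{equation}
They involve $\xi$ only on $[0,1]$ and do not require evenness.

\subsection{Exponential tilts}
\begin{lemma}\label{lem:tilt}
On an interval $[s,s']$, let $X_t=x+B_t+\int_s^t\Theta(r)M_r\,dr$. Here $B$ is a continuous centered Gaussian martingale with $B_s=0$ and covariance matrix $\Delta(t)$ at time $t$, the matrix $\Theta$ is bounded and deterministic, and $|\arctanh M^b_t-X^b_t|\le C$. Fix $\ell\in\R^n$ such that, for each $b$, we have $(\ell^{\mathsf T}\Theta(t))_b=0$ for almost every $t$ with $(\Delta(t)\ell)_b=0$. Let $\mathbb P_\theta$ have density proportional to $e^{\theta\ell\cdot X_{s'}}$. For each $\eps>0$ there is $c>0$ such that, as $\theta\to+\infty$,
\begin{gather}
 \mathbb P_\theta\Bigl(\sup_t|X_t/\theta-\Delta(t)\ell|>\eps\Bigr)\le e^{-c\theta^2},\label{eq:tiltpath}\\
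 \log\E e^{\theta\ell\cdot X_{s'}}=\tfrac12\theta^2\,\ell\cdot\Delta(s')\ell+\theta\,\ell\cdot x
 +\theta\int_s^{s'}\ell\cdot\Theta(t)\sgn(\Delta(t)\ell)\,dt+o(\theta),\label{eq:tilt}
\end{gather}
where the sign is taken coordinatewise.
\end{lemma}
\begin{proof}
Let $\mathbb Q_\theta$ have density proportional to $e^{\theta\ell\cdot B_{s'}}$. Under $\mathbb Q_\theta$, the process $B_t-\theta\Delta(t)\ell$ has the original law of $B$. The drift is bounded, so the event in \eqref{eq:tiltpath} has $\mathbb Q_\theta$-probability at most $e^{-c\theta^2}$, and $d\mathbb P_\theta/d\mathbb Q_\theta\le e^{C\theta}$. This gives \eqref{eq:tiltpath}.

The left side of \eqref{eq:tilt} equals the first two terms on the right plus $\log\mathbb Q_\theta[\exp(\theta\int\ell\cdot\Theta M)]$. Outside the event in \eqref{eq:tiltpath}, $M^b_t$ is close to $\sgn(\Delta(t)\ell)_b$ whenever $|(\Delta(t)\ell)_b|>2\eps$. Let $\theta\to\infty$ and then $\eps\to0$.
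\end{proof}

For the diffusion \eqref{eq:vector} and $\ell=\pm e_a$, the hypothesis holds because a Lipschitz function has zero derivative almost everywhere on a level set. Thus, as $\theta\to\pm\infty$,
\begin{equation}\label{eq:tail}
 \log\E\bigl[e^{\theta X^a_{s'}}\mid X_s\bigr]
 =\tfrac12\theta^2\bigl(\sC_{aa}(s')-\sC_{aa}(s)\bigr)+\theta X^a_s
 +|\theta|\sum_b\int_s^{s'}\gamma(t)\,d|\sC_{ab}(t)-\sC_{ab}(s)|+o(\theta).
\end{equation}
For the scalar diffusion between times $q$ and $q'$, the coefficient of $|\theta|$ is $A(q)-A(q')$.

\subsection{Two uniqueness statements}
\begin{lemma}\label{lem:backward}
If the scalar diffusion is started at time $q$ from a probability measure $\nu$, then the law of $Z_1$ determines $\nu$.
\end{lemma}
\begin{proof}
Use $\kappa$ as the time variable. After time $q$, the difference $w$ of two densities is an $H^1(\R)$-valued solution of $\partial w=\frac12w_{xx}-(\alpha uw)_x$. Since $u$ and $u_x$ are bounded, $\|\partial w-\frac12w_{xx}\|_{L^2}\le C\|w\|_{H^1}$. By backward uniqueness \cite{LM}, a solution of this inequality that vanishes at the final time vanishes at all earlier times. Let the time decrease to $q$.
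\end{proof}

An index $a$ on a scalar object will mean that it is defined for $(\beta_a^2\xi,h_a)$. Put $r_0=(q_{*,1}q_{*,2})^{1/2}$. For $|r|\le r_0$, let $(W_1,W_2)$ be Gaussian with means $h_a$, variances $\kappa_a(q_{*,a})$ and covariance $\beta_1\beta_2\kappa(r)$. Define
\[
 F(r)=\E\bigl[u_1(q_{*,1},W_1)\,u_2(q_{*,2},W_2)\bigr].
\]
This map comes from the study of chaos in \cite{Chen14}.

\begin{lemma}\label{lem:fixed}
The map $F$ has a unique fixed point $r_*$ in $[-r_0,r_0]$. If the two sets of parameters agree, then $r_*=q_*$. If $h_1h_2=0$, then $r_*=0$.
\end{lemma}
\begin{proof}
The variable $W_a$ has the law of the $a$th Parisi diffusion at time $q_{*,a}$. By \eqref{eq:contact}, $|F|\le r_0$, so a fixed point exists. For $|r|<r_0$, Gaussian integration by parts gives
\[
 F'(r)=\beta_1\beta_2\kappa'(r)\,\E\bigl[V_1(q_{*,1},W_1)V_2(q_{*,2},W_2)\bigr].
\]
The coefficients of $\xi$ are nonnegative, so $\kappa'(r)^2\le\kappa'(q_{*,1})\kappa'(q_{*,2})$ and $\kappa(r)^2<\kappa(q_{*,1})\kappa(q_{*,2})$. Thus $(W_1,W_2)$ is nondegenerate. The functions $V_a$ are not constant, so the Cauchy--Schwarz inequality is strict, and \eqref{eq:contact} gives $|F'(r)|<1$. This proves uniqueness.

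For equal parameters, $F(q_*)=q_*$ by \eqref{eq:contact}. At zero field we also have $F(0)=0$, so $q_*=0$. Hence $r_0=0$ whenever $h_1h_2=0$.
\end{proof}

\section{One-replica pressure comparisons}\label{sec:bands}
In this section we add a function of the local fields to Guerra's interpolation. We apply the resulting bound first to the whole cube and then to bands around barycenters.

\subsection{Interpolation with a source}
Fix $r\ge0$, $K\ge1$ and $\eps\in(0,1)$. Let $\cX$ be a nonempty subset of a product of finite sets $\mathcal S_i\subset[-2,2]$, $i\le N$, with $|R(x,x)-r|\le\eps$ on $\cX$. Let $\eta$ be $C^2$ on an interval containing $[0,r]$ and all overlaps in $\cX$. Assume that $\eta(0)=\eta'(0)=0$, that $|\eta''|\le K$, and that $\eta''\ge0$ at nonnegative arguments. Let $(W(x),Y(x))\in\R\times\R^N$ be a centered Gaussian process such that, for $t\in[-1,1]^N$ and $R=R(x,x')$,
\begin{equation}\label{eq:hyp}
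\begin{gathered}
 |\E W(x)W(x')-N\eta(R)|\le\eps N,\qquad
 |\E[t\cdot Y(x)\,W(x')]-N\eta'(R)R(t,x')|\le\eps N,\\
 \E(t\cdot Y(x))^2\le KN,\qquad |\E Y_i(x)^2-\eta'(r)|\le\eps .
\end{gathered}
\end{equation}
Let $f_i:\mathcal S_i\to\R$. Let $g_i:\mathcal S_i\times\R\to\R$ and its first two derivatives in the second variable be bounded by one.

For nondecreasing $\gamma:[0,r]\to[0,1]$, let $\varphi_i$ solve the scalar equation \eqref{eq:vector} on $[0,r]$ with $\sC=\eta'$ and terminal value $\log\sum_{x\in\mathcal S_i}e^{xy+f_i(x)}$. Let $Y_i^*$ be the endpoint of its diffusion started at zero. Given $Y_i^*$, sample $x_i^*$ with weights proportional to $e^{xY_i^*+f_i(x)}$.

\begin{lemma}\label{lem:interp}
For $|\theta|\le1$,
\begin{multline*}
 \frac1N\E\log\sum_{x\in\cX}\exp\Bigl(W(x)+\sum_i\bigl[f_i(x_i)+\theta g_i(x_i,Y_i(x))\bigr]\Bigr)\\
 \le\frac1N\sum_i\bigl[\varphi_i(0,0)+\theta\,\E g_i(x_i^*,Y_i^*)\bigr]-\frac12\int_0^r\gamma(s)s\eta''(s)\,ds+CK(\eps+\theta^2)+o_N(1).
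\end{multline*}
Here $C$ is absolute and $o_N(1)$ depends only on $K$ and $N$. When $\theta=0$, the process $Y$ is not needed.
\end{lemma}
\begin{proof}
By continuity we may take $\gamma$ to be a step function with distinct values in $(0,1)$. Let $(v_\omega)$ be the corresponding cascade weights. Let $B(\omega,\omega')\in[0,r]$ be the level at which two leaves separate, with $B(\omega,\omega)=r$. Take independent Gaussian fields $X_1,\dots,X_N$ on the leaves with covariance $\eta'(B)$, and a field $\Xi$ with covariance $B\eta'(B)-\eta(B)$. For $\tau\in[0,1]$, put
\begin{align*}
 U_\tau(x,\omega)={}&\sqrt\tau\bigl(W(x)+\sqrt N\,\Xi(\omega)\bigr)+\sqrt{1-\tau}\,x\cdot X(\omega)+\mathfrak p(x)\\
 &+\sum_i\Bigl[f_i(x_i)+\theta g_i\bigl(x_i,\sqrt\tau\,Y_i(x)+\sqrt{1-\tau}\,X_i(\omega)\bigr)\Bigr],
\end{align*}
and let $\phi(\tau)=N^{-1}\E\log\sum_{\omega,x}v_\omega e^{U_\tau(x,\omega)}$.

The term $\mathfrak p$ comes from Talagrand's positivity principle in the form \cite[Theorem~1]{Pan07}. For each $\eps'>0$, it provides a mixture of centered Gaussian fields on the unit sphere, with variance bounded independently of $N$, that has the following property. After any probability measure on the sphere is reweighted by $e^{\mathfrak p}$, two samples have inner product at most $-\eps'$ with mean probability at most $\eps'$. We evaluate this field at $x/|x|$, using any fixed direction if $x=0$. It changes $\phi$ by $O_{\eps'}(1/N)$.

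For a sample $(x^j,\omega^j)$, let $t^j$ be the vector of first derivatives of the $g_i$ at their current arguments. Gaussian integration by parts gives $2\phi'=\E\langle\mathcal E_{11}-\mathcal E_{12}\rangle+O(\eps)$. The error comes from the second derivatives of the $g_i$, which are multiplied by $\E Y_i(x)^2-\eta'(r)$. With $R=R(x^j,x^l)$ and $B=B(\omega^j,\omega^l)$, assumption \eqref{eq:hyp} gives
\begin{align*}
 \mathcal E_{jl}={}&\eta(R)-\eta(B)-\eta'(B)(R-B)\\
 &+\theta\bigl(\eta'(R)-\eta'(B)\bigr)\bigl(R(t^j,x^l)+R(t^l,x^j)\bigr)+O(\eps+K\theta^2).
\end{align*}
Hence $\mathcal E_{11}=O(K\eps+K\theta^2)$. If $R\ge0$, convexity and $\eta''\le K$ bound the first line below by $(\eta'(R)-\eta'(B))^2/(2K)$. Completing the square gives $\mathcal E_{12}\ge-C(\eps+K\theta^2)$. Negative values of $R$ contribute $O(K\eps')$ by the choice of $\mathfrak p$. So $\phi'\le CK(\eps+\theta^2+\eps')$.

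Now remove $\mathfrak p$ at the endpoints and use the cascade recursion \cite[Section~2.3]{PanBook}. At $\tau=1$, the field $\Xi$ adds $\frac12\int\gamma s\eta''$ to the left side of the lemma. At $\tau=0$, enlarge $\cX$ to the full product. The recursion then splits over sites. The $i$th term has value $\varphi_i(0,0)$ and derivative $\E g_i(x_i^*,Y_i^*)$ at $\theta=0$. Its second derivative in $\theta$ is a variance of $g_i$, so it is at most one. Finally, let $\eps'\to0$ slowly with $N$.
\end{proof}

Let $\sK_{q,z}\in\cP(\sE)$ be the law of $(\sigma,Z_1)$ given $Z_q=z$, where $\E[\sigma\mid Z_1]=\tanh Z_1$. A \emph{test function} on $\sE$ is one that is bounded by one together with its first two derivatives in the field.

\begin{proposition}\label{prop:one}
For $n=1$ and every neighborhood $U$ of $\sK_{0,h}$, we have $\E G(L_N\notin U)\le Ce^{-cN}$.
\end{proposition}
\begin{proof}
Let $g$ be a test function. Apply Lemma~\ref{lem:interp} with $W=H$, $Y=\nabla H$, $\eta=\xi$, $\gamma=\alpha$, $f_i(x)=hx$ and $g_i(x,y)=g(x,h+y)$. The pressure with source $\theta NL_N(g)$ is at most $P+\theta\sK_{0,h}(g)+C\theta^2+o(1)$. By \eqref{eq:cov}, both this log-partition function and $\log\mathcal Z_N$ are $C\sqrt N$-Lipschitz in the couplings. Gaussian concentration, the Parisi formula and Markov's inequality with small $\theta$ of either sign show that $|L_N(g)-\sK_{0,h}(g)|>\delta$ is exponentially unlikely. Finitely many test functions suffice for a given $U$.
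\end{proof}

\subsection{Nearly equidistant replicas}
Let $\bar d(\nu,\nu')\le2$ be the bounded-Lipschitz distance on $\cP(\sE)$, minimized over translations of $\nu$ in the field coordinate. It is Lipschitz in each argument, and it vanishes only on translates. Let $z_q:(-1,1)\to\R$ be the inverse of $u(q,\cdot)$. For $k$ replicas, put
\[
 m=\frac1k\sum_{j=1}^k\sigma^j,\qquad \nu_i=\frac1k\sum_{j=1}^k\delta_{(\sigma_i^j,\,y_i(\sigma^j))}.
\]

\begin{proposition}\label{prop:band}
Fix $q\in[0,1)$ and $\delta>0$. Let $\mathcal B_k$ be the event that
\begin{gather}
 |R_{jl}-q|\le1/k\quad(j\ne l),\label{eq:B1}\\
 |R(m,y(\sigma^j)-y(\sigma^1))|\le1/k\quad(j\le k),\label{eq:B2}\\
 \frac1N\sum_i(1-m_i^2)\,\bar d\bigl(\nu_i,\sK_{q,z_q(m_i)}\bigr)>\delta,\label{eq:B3}
\end{gather}
where terms with $|m_i|=1$ are zero. For every sufficiently large $k$, there are $c,C>0$ such that $\E G^{\otimes k}(\mathcal B_k)\le Ce^{-cN}$.
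\end{proposition}
\begin{proof}
Put $\eps=k^{-1/2}$. Implicit constants may depend on $\xi$ and $q$, but not on $k$. We take $N$ large after fixing $k$.

\emph{1. The field on a band.}
Let $\mathcal M$ be the set of $m\in\{-1,-1+2/k,\dots,1\}^N$ with $|R(m,m)-q|\le2/k$. Under \eqref{eq:B1}, the barycenter lies in $\mathcal M$, and the vectors $x^j=\sigma^j-m$ lie in
\[
 \cX_m=\{\sigma-m:\sigma\in\{-1,1\}^N,\ |R(\sigma,m)-q|\le2/k\}.
\]
They satisfy $\sum_jx^j=0$ and $R(x^j,x^l)=O(1/k)$ for $j\ne l$.

Fix $m\in\mathcal M$. Let $\Pi$ be the orthogonal projection onto $m^\perp$ if $q>0$, and the identity if $q=0$. Define
\begin{gather*}
 W(x)=H(m+x)-H(m)-\nabla H(m)\cdot x,\qquad Y(x)=\Pi\bigl(\nabla H(m+x)-\nabla H(m)\bigr),\\
 \eta(s)=\xi(q+s)-\xi(q)-\kappa(q)s .
\end{gather*}
For $x,x'\in\cX_m$ and $|t|,|t'|\le\sqrt N$, the quantities $R(m,x)$, $R(\Pi t,m)$ and $R(\Pi t-t,x)$ are $O(\eps)$. Expanding with \eqref{eq:cov} and writing $s=R(x,x')$ gives
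\begin{equation}\label{eq:bandcov}
\begin{aligned}
 N^{-1}\E W(x)W(x')&=\eta(s)+O(\eps),\\
 N^{-1}\E[t\cdot Y(x)\,W(x')]&=\eta'(s)R(t,x')+O(\eps),\\
 N^{-1}\E[t\cdot Y(x)\,t'\cdot Y(x')]&=\eta'(s)R(\Pi t,\Pi t')+\eta''(s)R(t,x')R(t',x)+O(\eps).
\end{aligned}
\end{equation}
So \eqref{eq:hyp} holds with $r=1-q$ and error $O(\eps)$. For its last condition, take $t=t'=\sqrt Ne_i$.

\emph{2. Reduction to a source.}
For $\bar z>0$, let $z_i$ be $z_q(m_i)$ truncated to $[-\bar z,\bar z]$, and put $\lambda_i=z_i+m_iA(q)$. Choose $\bar z_0$ with $1-u(q,\bar z_0)^2\le\delta/8$. Under \eqref{eq:B3}, at least $\delta N/4$ sites have $|z_q(m_i)|\le\bar z_0$ and $\bar d(\nu_i,\sK_{q,z_q(m_i)})>\delta/4$. Under \eqref{eq:B2}, the difference $y_i(\sigma^j)-Y_i(x^j)$ is independent of $j$ up to $O(1/k)$.

The family $\{\sK_{q,z}:|z|\le\bar z_0\}$ is compact. Hence there are finitely many test functions and a constant $\delta_1>0$, independent of $k$ and of $\bar z\ge\bar z_0$, with the following property. For large $k$, on $\mathcal B_k$, one of these functions $g$ and some $w\in\{-1,1\}^N$ satisfy
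\begin{equation}\label{eq:source}
 \frac1k\sum_{j=1}^kT_w(x^j)\ge\delta_1N,\qquad
 T_w(x):=\sum_iw_i\bigl[g(m_i+x_i,\lambda_i+Y_i(x))-\sK_{q,z_i}(g)\bigr].
\end{equation}
Here $w_i$ is the sign of the discrepancy at site $i$. It suffices to treat one $g$.

\emph{3. The pressure of one band.}
For $\theta\in(0,1)$, put $U(x)=W(x)+\lambda\cdot x+\theta T_w(x)$. Apply Lemma~\ref{lem:interp} with $\gamma(s)=\alpha(q+s)$ and $f_i(x)=\lambda_ix$. Substitution in the equation shows that, with $t=q+s$,
\[
 \varphi_i(s,y)=\Phi\bigl(t,\lambda_i+y-m_iA(t)\bigr)-m_i(\lambda_i+y)+\tfrac12m_i^2A(t).
\]
Along the associated diffusion, $\lambda_i+y-m_iA(t)$ is a Parisi diffusion started from $z_i$ at time $q$. So the term linear in $\theta$ cancels the centering in $T_w$. Moreover,
\[
 \varphi_i(0,0)=\Phi(q,z_i)-m_iz_i-\tfrac12m_i^2A(q),\qquad
 \int_0^{1-q}\gamma s\eta''\,ds=\int_q^1\alpha t\,d\kappa-qA(q).
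\]
Let $\Phi_*(v)=\inf_z(\Phi(q,z)-vz)$. The function $\Phi(q,z)-|z|$ decreases to a finite limit as $|z|\to\infty$. Therefore $\Phi(q,z_i)-m_iz_i\le\Phi_*(m_i)+o_{\bar z}(1)$, uniformly in $m_i$. Since $R(m,m)=q+O(1/k)$, we obtain
\begin{equation}\label{eq:upper}
 \frac1N\E\log\sum_{x\in\cX_m}e^{U(x)}\le\frac1N\sum_i\Phi_*(m_i)-\frac12\int_q^1\alpha t\,d\kappa+C(\eps+\theta^2)+o_{\bar z}(1)+o_N(1),
\end{equation}
with $C$ independent of $\bar z$.

\emph{4. Uniformity in $m$ and $w$.}
Let $F_{m,w}=k^{-1}\log\sum\exp\sum_jU(x^j)$, where the outer sum is over tuples that satisfy \eqref{eq:B1} and have barycenter $m$. Dropping the constraints bounds $N^{-1}\E F_{m,w}$ by the left side of \eqref{eq:upper}.

The gradient of $F_{m,w}$ in the couplings is an average of coefficient vectors of Gaussian variables
\[
 \frac1k\sum_j\bigl(W(x^j)+\theta\,t^j\cdot Y(x^j)\bigr),\qquad t^j\in[-1,1]^N .
\]
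We bound their variances with \eqref{eq:bandcov}. For $j\ne l$ we have $s=O(1/k)$, so all terms are $O(\eps)$ except $\eta''(s)R(t^j,x^l)R(t^l,x^j)$. The matrix $(R(x^j,x^l))$ has bounded operator norm, so $\sum_{j,l}R(t^j,x^l)^2=O(k)$. Thus the variances are $O(\eps N)$.

Gaussian concentration bounds the probability that $F_{m,w}>\E F_{m,w}+k^{-1/8}N$ by $\exp(-ck^{1/4}N)$. There are at most $(2k+2)^N$ pairs $(m,w)$. For large $k$, none of these events occurs, outside a set of probability $e^{-N}$.

\emph{5. The energy of the barycenter.}
Put $b=\sqrt k$. Apply Lemma~\ref{lem:interp} on $\mathcal M$ with $\theta=0$, $r=q$, $W=bH$, $\eta=b^2\xi$, $\gamma=\alpha/b$ and $f_i(v)=b(hv+\Phi_*(v))$. Here $K=O(b^2)$, and the error in the self-overlap is $2/k$. The terminal value is at most $b\Phi(q,h+y/b)+\log(k+1)$, and $b\Phi(s,h+y/b)$ solves the equation. Dividing by $b$ gives
\begin{equation}\label{eq:lower}
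 \frac1N\E\max_{m\in\mathcal M}\Bigl[H(m)+\sum_i\bigl(hm_i+\Phi_*(m_i)\bigr)\Bigr]
 \le\Phi(0,h)-\frac12\int_0^q\alpha t\,d\kappa+\frac{C\log k}{\sqrt k}+o_N(1).
\end{equation}
This maximum is $C\sqrt N$-Lipschitz in the couplings.

\emph{6. Conclusion.}
Since $\sum_jx^j=0$, we have $\sum_jH(\sigma^j)=kH(m)+\sum_j(W(x^j)+\lambda\cdot x^j)$. Thus \eqref{eq:source} bounds the unnormalized weight of the tuples under consideration by
\[
 \sum_{m,w}\exp\Bigl(k\Bigl[H(m)+h\sum_im_i+F_{m,w}-\theta\delta_1N\Bigr]\Bigr).
\]
By \eqref{eq:upper}, \eqref{eq:lower} and concentration, outside an exponentially unlikely event this is at most
\[
 \exp\Bigl(kN\bigl[P-\theta\delta_1+C\theta^2+o_{\bar z}(1)+o_k(1)\bigr]\Bigr).
\]
Choose $\theta$ small, then $\bar z$ large, then $k$ large, so that the bracket is at most $P-\theta\delta_1/2$. Finally, $\log\mathcal Z_N\ge N(P-\theta\delta_1/4)$ outside an exponentially unlikely event. Dividing by $\mathcal Z_N^k$ completes the proof.
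\end{proof}

\section{Limits with no exponential cost}\label{sec:tilted}
In this section we represent by a vector diffusion every limit of the empirical law that is not exponentially unlikely.

Fix $n$ and parameters $(\beta_a,h_a)_{a\le n}$. Let $\bG=\bigotimes_aG_a$, and define $L_N$ with the fields $y_i^a=h_a+\beta_a\partial_iH(\sigma^a)$. Call $L\in\cP(\sE^n)$ \emph{attainable} if
\[
 \limsup_{N\to\infty}N^{-1}\log\E\,\bG(L_N\in U)=0\quad\text{for every neighborhood $U$ of $L$}.
\]
By \eqref{eq:cov}, each $\nabla H(\sigma)$ has a covariance matrix of bounded norm. A union bound gives
\begin{equation}\label{eq:tight}
 \mathbb P\Bigl(\max_\sigma|\nabla H(\sigma)|^2>CN\Bigr)\le e^{-N}.
\end{equation}

\begin{proposition}\label{prop:rep}
Let $L$ be attainable, and put $D_{ab}=\int\sigma^a\sigma^b\,dL$. There are a probability measure $\zeta$ with support $\cT\subset[0,n)$ and a nondecreasing map $\pi$ from $\cT\cup\{n\}$ to the positive semidefinite matrices, with $\tr\pi(s)=s$ and $\pi(n)=D$, such that the following holds.

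Put $s_0=\min\cT$, $q_a=\pi_{aa}$ and $\gamma(s)=\zeta([0,s])$. Put $\sC_{ab}=\beta_a\beta_b\kappa(\pi_{ab})$, interpolated linearly across the gaps of $\cT\cup\{n\}$. Let $X$ solve \eqref{eq:vector} on $[s_0,n]$, where $X_{s_0}$ is Gaussian with mean $(h_a)$ and covariance $\sC(s_0)$. Then:
\begin{enumerate}
\item[(i)] $L$ is the law of $(\sigma^a,X_n^a)_{a\le n}$, where given $X$ the signs $\sigma^a$ are independent with means $\tanh X^a_n$;
\item[(ii)] $\E M_s^aM_s^b=\pi_{ab}(s)$ for $s\in\cT$;
\item[(iii)] $X_n^a$ has the law of the endpoint of the $a$th Parisi diffusion;
\item[(iv)] for $s\in\cT$, given $X_s$, the variable $X^a_n$ has the law of that endpoint when the diffusion is started at time $q_a(s)$ from the point $z$ with $u_a(q_a(s),z)=M^a_s$.
\end{enumerate}
\end{proposition}

The map $\pi$ is Lipschitz because it is monotone and parametrized by its trace. The path $\sC$ is nondecreasing by the Schur product theorem.

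\begin{proof}
\emph{1. A tilted measure.}
Let $(f_j)$ be a convergence-determining sequence on $\sE^n$, bounded by one together with its field derivatives of order at most two. Put
\[
 d_N=\sum_j2^{-j}\bigl(L_N(f_j)-L(f_j)\bigr)^2 .
\]
Along a subsequence there are $\eps_N\to0$, with $\eps_N\ge N^{-1/2}$, such that $\E\bG(d_N\le\eps_N)\ge e^{-\eps_NN}$. Put $\lambda=\eps_N^{1/4}$. The variable $\log\bG(e^{-\lambda Nd_N})$ is nonpositive and $C\sqrt N$-Lipschitz in the couplings. It exceeds $-3\eps_NN$ with probability at least $e^{-3\eps_NN}$. By concentration, it is at least $-C\eps_N^{1/2}N=-o(\lambda N)$ with probability tending to one.

We add the perturbation of \cite[Section~5]{Pan18}. Two tuples have an $n\times n$ overlap matrix $\mathbf R$. Enumerate as $(c_j)$ the finite products of the functions $w\cdot\mathbf R^{\circ p}w$, where $p\ge1$, $w\in\mathbb Q^n$, and $\circ p$ is the entrywise power. Each $c_j$ is the covariance of a polynomial $\mathfrak h_j$ in the spins with Gaussian coefficients, which we take independent of everything else. Put $\mathfrak h=N^{1/3}\sum_ja_jx_j\mathfrak h_j$, where $x_j\in[1,2]$. Choose $a_j>0$ to decay so fast that $\mathfrak h$ has variance $O(N^{2/3})$ and its terms involving the last two sites have variance $O(N^{-1/3})$. Then $\E\max|\mathfrak h|=O(N^{5/6})=o(\lambda N)$.

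Let $\nu$ be the probability measure proportional to $e^{-\lambda Nd_N+\mathfrak h}\,\bG$. With probability tending to one, $d\nu/d\bG\le\exp(-\lambda Nd_N+o(\lambda N))$. Uniformly in $(x_j)$, this has two consequences. First, $L_N\to L$ in probability under $\E\nu$. Second,
\begin{equation}\label{eq:transfer}
 \E\bG^{\otimes k}(\mathcal B)\le Ce^{-cN}\quad\Longrightarrow\quad\E\nu^{\otimes k}(\mathcal B)\to0 .
\end{equation}
The law of the system is invariant under permutations of the sites.

\emph{2. Removing two sites.}
Let $I=\{N-1,N\}$, and let $\rho$ denote the spins outside $I$. Sorting monomials by their number of indices in $I$ gives
\[
 H(\sigma)=H^0(\rho)+\sum_{i\in I}\sigma_i\mathfrak z_i(\rho)+H^2(\sigma),
\]
with independent Gaussian terms. Each $\mathfrak z_i$ has covariance $\kappa(\rho\cdot\rho'/N)$. The variances of $H^2$ and of $\partial_iH^2$, for $i\in I$, are $O(1/N)$. Define $d_N^0$, $\mathfrak h^0$ and $\nu^0$ as above, using only $H^0$ and the sites outside $I$, and keeping the normalization by $N$. For $i\in I$, put $\hat y_i^a=h_a+\beta_a\mathfrak z_i(\rho^a)$. Define
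\[
 \nu^*(\sigma)=\mathcal N^{-1}\nu^0(\rho)\exp\sum_{a,\,i\in I}\sigma_i^a\hat y_i^a,\qquad
 \mathcal N=\nu^0\Bigl(\prod_{a,\,i\in I}2\cosh\hat y_i^a\Bigr)\ge1 .
\]
Then $\nu$ is proportional to $e^{\Upsilon}\nu^*$, where
\[
 \Upsilon=\sum_a\beta_aH^2(\sigma^a)+(\mathfrak h-\mathfrak h^0)-\lambda N(d_N-d_N^0).
\]

Fix a tuple and condition on $H^0$ and $\mathfrak h^0$. Let $v$ be the vector of changes in the local fields outside $I$ caused by removing $I$. It is centered Gaussian. By \eqref{eq:cov}, $\E|v|^2=O(1)$, and $\E(t\cdot v)^2=O(1)$ whenever $t$ has bounded entries. Taylor's formula gives
\[
 N(d_N-d_N^0)=O(1)+t\cdot v+O(|v|^2),
\]
where $t$ has bounded entries and is determined by the tuple and $H^0$. Since $\lambda\to0$, the conditional mean of $(e^\Upsilon-1)^2$ tends to zero uniformly.

Using $\mathcal N\ge1$ and Cauchy--Schwarz, we get $\E\nu^*(|e^\Upsilon-1|)\to0$. Hence $\E\|\nu-\nu^*\|_{\rm TV}\to0$. In the same way, $\E\nu^*(|y_i^a-\hat y_i^a|)\to0$ for $i\in I$. Also, $\nu^0(\cdot)\le\mathcal N\nu^*(\cdot)$ and $\E\mathcal N\le C$. So the self-overlap matrix converges in probability to $D$ under $\E\nu^0$.

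\emph{3. Synchronization.}
The log-partition function of $\nu^0$ has fluctuations $O(\sqrt N)=o(N^{2/3})$, and the self-overlap is asymptotically constant. These are the two inputs to the perturbative proof of the Ghirlanda--Guerra identities \cite[Section~3.2]{PanBook}. We may therefore choose $(x_j)$, depending on $N$, so that every limit of the block overlap array $(\mathbf R_{jl})$ under $\E\nu^0$ satisfies the identities for all the functions $c_j$. Pass to such a limit.

The synchronization theorem \cite[Section~5]{Pan18} states that, for such an array, $\mathbf R_{jl}=\pi(T_{jl})$ for $j\ne l$. Here $T_{jl}=\tr\mathbf R_{jl}$, and $\pi$ is deterministic, Lipschitz, nondecreasing and positive semidefinite. By \cite{PanUM} and \cite[Section~2.4]{PanBook}, $T$ is the RPC array of its marginal $\zeta$. Positive semidefiniteness of the block array gives $\pi(s)\le D$ on $\cT=\supp\zeta$, so we may set $\pi(n)=D$.

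\emph{4. The law of a site.}
Consider $k$ tuples sampled from $\nu^*$, and a bounded continuous function of their overlaps and of their spins and fields $\hat y$ on $I$. Approximate $\mathcal N$ by an average over auxiliary samples from $\nu^0$. Since $\mathcal N\ge1$, the error is uniform in $\nu^0$. After integrating out the Gaussian fields, this shows that the expectation is a continuous functional of the law of the overlap array under $\E\nu^0$; compare \cite[Appendix~B.4]{AP}. We may therefore compute its limit by approximating $\zeta$ with finitely supported measures on $\cT$.

For a finite cascade, the Bolthausen--Sznitman invariance \cite{BS,PanBook} applies. Reweighting preserves the law of $T$. Given $T$, the increments on the edges are Gaussian increments reweighted by $e^{\gamma\Psi}$ and normalized, which are the transitions of $X$. Above the last level, each sample has its own increment, with $\gamma=1$. The recursion is additive over the two sites, so they are independent given $T$. These statements pass to the limit because $X$ is continuous in $\gamma$ and in the branching times.

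Let $\Lambda^X_T$ be the law of the endpoints and signs of $k$ copies of $X$ that branch at the times $T_{jl}$. Let $L_N^{(k)}$ be the empirical law over sites of the spins and fields of $k$ tuples. Site symmetry and the conditional independence of two sites identify the first two conditional moments of $L_N^{(k)}(f)$ for each bounded continuous $f$. Thus
\begin{equation}\label{eq:joint}
 \bigl((\tr\mathbf R_{jl})_{j<l\le k},L_N^{(k)}\bigr)\Longrightarrow(T,\Lambda_T^X)\qquad\text{under }\E\nu^{\otimes k}.
\end{equation}

\emph{5. The four properties.}
Taking $k=1$ gives (i). Taking $k=2$ and expressing $\mathbf R_{12}$ through $L_N^{(2)}$ gives (ii) for $\zeta$-almost every $s$, and hence on $\cT$ by continuity. Since $|M_s^a|<1$, we have $q_a(s)<1$ on $\cT$, and so $n\notin\cT$. Proposition~\ref{prop:one} and \eqref{eq:transfer} give (iii).

Fix $s\in\cT$ and $a$, and put $q=q_a(s)$. Let $[s_-,s_+)$ be an interval with $s$ in its interior. Suppose that $j$ samples have all their mutual values of $T$ in this interval. By ultrametricity and the Ghirlanda--Guerra identities, a further sample preserves this property with conditional probability
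\[
 \zeta([0,s_+))-j^{-1}\zeta([0,s_-))>0 .
\]
So the support of the limit in \eqref{eq:joint} contains the point at which all $T_{jl}$ equal $s$.

At that point, the $a$th coordinates of the $k$ tuples have mutual overlap $q$, and the left side of \eqref{eq:B2} is zero by symmetry. On the event of probability at least $1-e^{-N}$ given by \eqref{eq:tight}, the fields are uniformly integrable, so all quantities in \eqref{eq:B1}--\eqref{eq:B3} are continuous functions of $L_N^{(k)}$. Proposition~\ref{prop:band}, applied to $G_a$, and \eqref{eq:transfer} therefore give, for all large $k$,
\[
 \E\bigl[(1-m^2)\,\bar d(\hat\nu,\sK_{q,z_q(m)})\bigr]\le\delta .
\]
Here $\hat\nu$ is the empirical law of $k$ conditionally independent copies of $(\sigma^a,X^a_n)$ given $X_s$, and $m$ is their mean spin. The kernel and $z_q$ are those of the $a$th model.

Let $k\to\infty$ and then $\delta\to0$. We find that $\Law(\sigma^a,X_n^a\mid X_s)$ is a translate of $\sK_{q,z_q(M_s^a)}$. Under both laws the conditional mean of the sign is the hyperbolic tangent of the field. So the translation is zero, which proves (iv).
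\end{proof}

\section{Rigidity of the vector diffusion}\label{sec:rigidity}
In this section we show that the diffusion of Proposition~\ref{prop:rep} branches along a tree, and we prove Theorems~\ref{thm:tree} and~\ref{thm:chaos}. We keep the notation of that proposition and write $\overline\cT=\cT\cup\{n\}$.

\subsection{The coordinates are scalar Parisi diffusions}
\begin{lemma}\label{lem:markov}
For $s\in\overline\cT$, we have $M_s^a=u_a(q_a(s),X_s^a)$, and $X_s^a$ has the law of the $a$th Parisi diffusion at time $q_a(s)$. For $s<s'$ in $\overline\cT$, the law of $X^a_{s'}$ given $X_s$ is the scalar transition from $X_s^a$ between times $q_a(s)$ and $q_a(s')$. Finally, $\pi_{ab}(s_0)$ is the fixed point of Lemma~\ref{lem:fixed} for the parameters $a$ and $b$.
\end{lemma}
\begin{proof}
For $s\in\cT$, apply \eqref{eq:tail} to the two descriptions of the law of $X_n^a$ given $X_s$ in Proposition~\ref{prop:rep}(iv). The terms that are odd in $\theta$ are $\theta X_s^a$ and $\theta z$. Hence $z=X_s^a$, which is the first assertion. The next two follow from (iii), (iv) and Lemma~\ref{lem:backward}.

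The variable $X_{s_0}^a$ is Gaussian, so its log-Laplace transform has no term in $|\theta|$. By \eqref{eq:tail}, $\alpha_a$ vanishes before $q_a(s_0)$. Thus $q_a(s_0)\le q_{*,a}$. On $[0,q_{*,a}]$, the function $u_a$ solves the backward heat equation. Adding independent Gaussian noise to the two arguments in (ii) therefore gives $\pi_{ab}(s_0)=F(\pi_{ab}(s_0))$.
\end{proof}

\subsection{Correlated noise forces equality}
\begin{lemma}\label{lem:key}
For $s<s'$ in $\overline\cT$, put $\Delta=\sC(s')-\sC(s)$. Then
\[
 \gamma(s)\sum_{a,b}|\Delta_{ab}|\,\E\bigl(M^a_{s'}-\sgn(\Delta_{ab})M^b_{s'}\bigr)^2\le C\,\zeta((s,s'))\,(s'-s).
\]
\end{lemma}
\begin{proof}
Put $\epsilon=\zeta((s,s'))(s'-s)$. On $[s,s')$ we have $0\le\gamma-\gamma(s)\le\zeta((s,s'))$. Fix $a$, and write $q=q_a(s)$, $q'=q_a(s')$ and $A_a^\Delta=\int_q^{q'}\alpha_a\,d\kappa_a$. By Lemma~\ref{lem:markov}, we can compute the coefficient of $|\theta|$ in \eqref{eq:tail} in two ways. This gives
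\begin{equation}\label{eq:first}
 A_a^\Delta=\gamma(s)\sum_b|\Delta_{ab}|+O(\epsilon).
\end{equation}

Next we compute $Q=\E[(X^a_{s'}-X^a_s)M^a_{s'}]$ in two ways. By \eqref{eq:hess} and \eqref{eq:ito},
\[
 Q=\sum_b\Delta_{ab}\bigl(\E\,\partial_a\partial_b\Psi(s',X_{s'})+\gamma(s)\Gamma_{ab}(s')\bigr)+O(\epsilon).
\]
The support of $X_{s'}$ is an affine space parallel to the range of $\sC(s')$. On this space, $\partial_a\Psi(s',x)=u_a(q',x_a)$. Since $0\le\Delta\le\sC(s')$, the vector $\Delta e_a$ is tangent to it. Differentiating in that direction gives $\sum_b\Delta_{ab}\partial_a\partial_b\Psi=\Delta_{aa}V_a(q',x_a)$. Hence
\begin{equation}\label{eq:second}
 Q=\Delta_{aa}\E V_a(q',X^a_{s'})+\gamma(s)\sum_b\Delta_{ab}\Gamma_{ab}(s')+O(\epsilon).
\end{equation}

For the scalar diffusion, $\alpha_a$ and $t\mapsto\E u_a(t,Z_t)^2$ are nondecreasing. So \eqref{eq:hess} gives, for $t\le q'$,
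\[
 \E V_a(t,Z_t)+\alpha_a(t)\E u_a(t,Z_t)^2\ge\E V_a(q',Z_{q'})+\alpha_a(t)\E u_a(q',Z_{q'})^2 .
\]
Insert this in the scalar form of \eqref{eq:ito} and use Lemma~\ref{lem:markov}. We obtain
\begin{equation}\label{eq:third}
 Q\ge\Delta_{aa}\E V_a(q',X^a_{s'})+A_a^\Delta\,\Gamma_{aa}(s').
\end{equation}
Combining \eqref{eq:first}--\eqref{eq:third} gives
\[
 \gamma(s)\sum_b\bigl(|\Delta_{ab}|\,\Gamma_{aa}(s')-\Delta_{ab}\Gamma_{ab}(s')\bigr)\le C\epsilon .
\]
Sum over $a$ and symmetrize in $a$ and $b$.
\end{proof}

Say that distinct coordinates $a$ and $b$ are \emph{tied} at $s$ if $M_s^a=eM_s^b$ almost surely for some $e\in\{-1,1\}$. Ties are transitive. By the martingale property, a tie at $s$ holds with the same sign at all earlier times.

\begin{lemma}\label{lem:ties}
No two coordinates are tied at $n$. If $a$ and $b$ are tied with sign $e$ at $s\in\cT$ and $q_a(s)>0$, then $X_s^a=eX_s^b$, $\beta_a=\beta_b$ and $h_a=eh_b$. If moreover $e=-1$, then $\xi$ is even.
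\end{lemma}
\begin{proof}
Suppose there is a tie at $s\in\overline\cT$, and $q=q_a(s)>0$. Then $q_b(s)=q$. By \eqref{eq:logit}, $X_s^a-eX_s^b$ is bounded. Its law is equivalent to a Gaussian law with mean $h_a-eh_b$, so it equals this constant. The variables $X^a_s$ and $eX^b_s$ have the same sign and full support, so the constant is zero. It also follows that $\sC_{aa}(s)=\sC_{bb}(s)=e\,\sC_{ab}(s)$. Hence $\beta_a=\beta_b$ and $\kappa(\pi_{ab}(s))=e\kappa(q)$.

If $s=n$, this forces $|D_{ab}|=1$, whereas $D_{ab}=\E M_n^aM_n^b$ by Proposition~\ref{prop:rep}(i). If $s\in\cT$, then $\pi_{ab}(s)=eq$. For $e=-1$, the identity $\kappa(-q)=-\kappa(q)$ forces $b_p=0$ for all odd $p$.
\end{proof}

Let $s_{ab}$ be the largest point of $\cT$ at which $a$ and $b$ are tied. If there is none, let $s_{ab}=s_0$.

\begin{lemma}\label{lem:split}
For $a\ne b$, the function $\sC_{ab}$ is constant on $[s_{ab},n]$.
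\end{lemma}
\begin{proof}
Take $s<s'$ in $\overline\cT$. Suppose that either $s>s_{ab}$, or $s=s_{ab}$ is the left endpoint of a gap. Then $\gamma(s)>0$. The function $\min_e\E(M_t^a-eM_t^b)^2$ is nondecreasing, so it is at least some $d>0$ for all $t\in\overline\cT\cap(s,n]$.

Partition $[s,s']$ by points of $\overline\cT$ into intervals that are gaps or have length at most $\eps$. For a gap, the right side in Lemma~\ref{lem:key} is zero. Summing that lemma over the partition gives
\[
 \gamma(s)\,d\,|\sC_{ab}(s')-\sC_{ab}(s)|\le C\eps .
\]
Let $\eps\to0$. If $s_{ab}$ is a limit from the right of points of $\cT$, conclude by continuity.
\end{proof}

\subsection{Completion of the proofs}
We use the following consequence of the Cole--Hopf recursion. If $\sC'$ is block diagonal after time $s$, then $\Psi$ is a sum over the blocks after time $s$, and the blocks of $X$ evolve independently given $X_s$.

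\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Take $\beta_a=1$ and $h_a=h$ for all $a$, and let $L$ be attainable. By Lemmas~\ref{lem:markov} and~\ref{lem:fixed}, every entry of $\pi(s_0)$ equals $q_*$. So all pairs are tied at $s_0$, and $s_{ab}\ge\min(s_{ac},s_{cb})$.

By Lemma~\ref{lem:ties}, a tie with $q_a(s)>0$ has sign $+1$ unless the model is symmetric. In the symmetric case, the signs of such ties do not depend on the time and multiply along chains of ties. They therefore have the form $e_ae_b$, and we replace $(\sigma^a,X^a)$ by $(e_a\sigma^a,e_aX^a)$. A tie with $q_a(s)=0$ has $X_s^a=X_s^b=h$. In all cases we now have $X^a_s=X^b_s$ for $s\in\cT\cap[s_0,s_{ab}]$.

For $s\in\cT$, put distinct $a$ and $b$ in the same block if $s_{ab}>s$. By Lemma~\ref{lem:split}, these blocks evolve independently given $X_s$. By Lemma~\ref{lem:markov}, the common value in each block follows the scalar Parisi transition until that block splits, or until the end for a singleton. Induction over the finitely many times $s_{ab}$ shows that $L$ is the branching law with splitting times $q_a(s_{ab})\ge q_*$. Conditional independence after $s_{ab}$ also gives
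\[
 D_{ab}=\E M^a_nM^b_n=\E M^a_{s_{ab}}M^b_{s_{ab}}=q_a(s_{ab}).
\]
Thus, after undoing the sign changes, $D\in\mathcal D_n$ and $L=\Lambda_D$.

By \eqref{eq:tight}, $L_N$ lies in a fixed compact set outside an event of probability $e^{-N}$. The overlap matrix is a continuous function of $L_N$. Every point of this compact set that corresponds to a pair outside $U$ is not attainable, so it has a neighborhood of exponentially small probability. A finite subcover proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
Take $n=2$, and let $L$ be attainable. By Lemma~\ref{lem:ties} and the hypothesis, a tie can occur only where $\pi(s)=0$. In every case, then, $\pi_{12}(s_{12})=\pi_{12}(s_0)$, and this equals $r_*$ by Lemma~\ref{lem:markov}. By Lemma~\ref{lem:split}, the coordinates are conditionally independent after $s_{12}$. Hence $D_{12}=\pi_{12}(s_{12})=r_*$. The same compactness argument finishes the proof.
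\end{proof}

\section{Identification of the overlap law}\label{sec:weights}
In this section we return to general couplings and to the untilted Gibbs measure. We combine Theorem~\ref{thm:tree} with integration by parts to determine the conditional law of a new overlap.

\subsection{General couplings}
We use Lindeberg's replacement method, as in \cite{CH}. Put $a_p=b_pN^{-(p-1)/2}$.

\begin{lemma}\label{lem:lindeberg}
For general couplings, the probabilities in Theorems~\ref{thm:tree} and~\ref{thm:chaos} tend to zero.
\end{lemma}
\begin{proof}
Let $\chi\in[0,1]$ be a smooth function of the overlaps and of finitely many averages $L_N(f)$, where the $f$ have bounded derivatives up to order three. Suppose that $\chi$ vanishes near the compact set described in the theorem. It suffices to show that $\E\bG(\chi)\to0$.

For Gaussian couplings, $\E\bG(\chi>0)\le Ce^{-cN}$. By Jensen's inequality, $\mathcal F=\log\bG(e^{cN\chi/2})$ then has mean at most $C$. The derivative of $H(\sigma)$ in a coupling of order $p$ has absolute value $a_p$, and the derivative of $\nabla H(\sigma)$ has $\ell^1$ norm at most $pa_p$. So the third derivative of $\mathcal F$ in that coupling is $O((pa_p)^3)$. Replacing the couplings one at a time changes $\E\mathcal F$ by at most $C\sum_pN^p(pa_p)^3=O(\sqrt N)$. Since $\mathcal F\ge cN\bG(\chi)/2$, the claim follows.
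\end{proof}

Fix a subsequential limit of the overlap array. By Lemma~\ref{lem:lindeberg}, its finite submatrices lie in $\mathcal D_n$ almost surely. In particular, $S$ is nonnegative and ultrametric. We set $S_{ll}=R_{ll}=1$. Write $(\sigma^l,y^l)$ for the spin and field of replica $l$ at the first site. By site symmetry and Lemma~\ref{lem:lindeberg}, these variables converge jointly with the overlaps. In the limit, their conditional law given the overlaps is the branching law $\Lambda_R$.

For a family $(v_l)$ of random variables, define
\[
 \cI_n[v_l]=\sum_{l=1}^n\E[v_l\mid\cR_n]-n\,\E[v_{n+1}\mid\cR_n].
\]

\begin{lemma}\label{lem:stein}
Let $g=g(y^1,\dots,y^n)$ be smooth, with $g$ and $\nabla g$ of at most exponential growth. In the limit, for $i\le n$,
\[
 \E\Bigl[(y^i-h)g-\sum_{j\le n}\kappa(R_{ij})\partial_jg\Bigm|\cR_n\Bigr]=\cI_n\bigl[\kappa(R_{il})\sigma^lg\bigr].
\]
\end{lemma}
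\begin{proof}
First let $g$ have compact support, and multiply by a continuous function of the first $n$ replicas' overlaps. At finite $N$, the variable $y^i-h$ is linear in the couplings. Apply
\[
 \E[J\phi(J)]=\E\phi'(J)+O(\|\phi''\|_\infty)
\]
to each coupling that involves the first site. There are at most $pN^{p-1}$ of order $p$, and each gives an error $O((pa_p)^3)$. The total error is $O(N^{-1/2})$. By \eqref{eq:cov}, the main terms are those in the statement, up to $O(1/N)$. Pass to the limit. The limiting fields have Gaussian tails, so the restriction on the support can be removed.
\end{proof}

\subsection{Thresholds above a positive overlap}
Define the signed measure
\[
 \fd_n=n\Law(S_{1,n+1}\mid\cR_n)-\mu-\sum_{l=2}^n\delta_{S_{1l}} .
\]
Its total mass is zero, and
\begin{equation}\label{eq:defect}
 \cI_n[\psi(S_{1l})]=\psi(1)-\mu(\psi)-\fd_n(\psi).
\end{equation}
We must show that $\fd_n=0$.

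For $\ell\in\R^n$, put $c_l=\sum_{j\le n}\ell_j\kappa(R_{jl})$ and
\[
 \phi(\theta)=\log\E[e^{\theta\ell\cdot y}\mid\cR_n]-\tfrac12\theta^2\sum_{j\le n}\ell_jc_j-\theta h\sum_{j\le n}\ell_j .
\]
Let $\E_\theta$ denote expectation under the branching law, given the overlaps, tilted by $e^{\theta\ell\cdot y}$. The normalizing constant is $\cR_n$-measurable. Lemma~\ref{lem:stein} with $g=e^{\theta\ell\cdot y}$ therefore gives
\begin{equation}\label{eq:phi}
 \phi'(\theta)=\cI_n[c_l\,\E_\theta\sigma^l].
\end{equation}
By continuity, this holds almost surely for all $\theta$ and $\ell$ at once. In particular, $\ell$ may depend on the first $n$ replicas' overlaps. For the choices of $\ell$ below, Lemma~\ref{lem:tilt} applies to the branching diffusions, with $\Theta=\alpha\kappa'\,\mathrm{Id}$. It gives $c_l\E_\theta\sigma^l\to|c_l|$ as $\theta\to\infty$, and so
\begin{equation}\label{eq:abs}
 \cI_n[\,|c_l|\,]=\lim_{\theta\to\infty}\phi(\theta)/\theta .
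\end{equation}

\begin{lemma}\label{lem:above}
Almost surely, $\fd_n(\kappa)=0$. If $2\le j\le n$ and $S_{1j}>0$, then $\fd_n$ vanishes on $(S_{1j},1]$.
\end{lemma}
\begin{proof}
Integration by parts gives
\begin{equation}\label{eq:A}
 A(\tau)=\kappa(1)-\kappa(\tau)-\mu\bigl((\kappa-\kappa(\tau))_+\bigr).
\end{equation}
For $\ell=e_1$, equations \eqref{eq:abs} and \eqref{eq:tilt} give $\cI_n[\kappa(S_{1l})]=A(0)$. By \eqref{eq:defect} and \eqref{eq:A}, this is the first assertion.

For the second, we may take $j=2$. Let $r=S_{12}<\tau<1$, and put $\lambda=\kappa(\tau)/\kappa(r)>1$. Choose $\ell=e_1-\lambda\sgn(R_{12})e_2$. The sign structure of $\mathcal D_3$ and ultrametricity give
\[
 |c_l|=|\kappa(S_{1l})-\lambda\kappa(S_{2l})|
 =\lambda\kappa(S_{2l})-\kappa(S_{1l})+2\bigl(\kappa(S_{1l})-\kappa(\tau)\bigr)_+ .
\]
Indeed, $S_{2l}=r$ if $S_{1l}>r$, and $S_{2l}\ge S_{1l}$ otherwise.

Reflect the second path if $R_{12}<0$. In Lemma~\ref{lem:tilt}, the first path is then displaced by $\theta(\kappa(t)-\lambda\kappa(t\wedge r))$, which has the sign of $t-\tau$ for $t>0$. The displacement of the second path is negative. So the right side of \eqref{eq:abs} is $(\lambda-1)A(0)+2A(\tau)$. Subtracting the first assertion for replicas $1$ and $2$ leaves
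\[
 \cI_n\bigl[(\kappa(S_{1l})-\kappa(\tau))_+\bigr]=A(\tau).
\]
By \eqref{eq:defect} and \eqref{eq:A}, $\fd_n((\kappa-\kappa(\tau))_+)=0$ for all $\tau\in(r,1)$. These functions determine a measure on $(r,1]$.
\end{proof}

\subsection{Completing the conditional overlap law}
\begin{proof}[Proof of Theorem~\ref{thm:gg}]
Let $\varrho=\Law(S_{12})$. Lemma~\ref{lem:above} with $n=1$ gives $\varrho(\kappa)=\mu(\kappa)$. If $\varrho=\delta_0$, then $\mu=\delta_0$ and the theorem is trivial. Otherwise, put $t_0=\inf(\supp\varrho\setminus\{0\})$.

\emph{1. Weights.}
Take $\ell=e_1$, and define
\[
 \psi_\theta(t)=\kappa(t)\,\E_\theta[1-u(t,Z_t)]\ge0,
\]
where the scalar diffusion is tilted by $e^{\theta Z_1}$. Then $c_l\E_\theta\sigma^l=\kappa(S_{1l})-\psi_\theta(S_{1l})$. The function $\phi$ is deterministic and does not depend on $n$. By \eqref{eq:phi}, the same is true of $\cI_n[\psi_\theta(S_{1l})]$. Comparison with $n=1$ gives
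\begin{equation}\label{eq:weights}
 n\,\E[\psi_\theta(S_{1,n+1})\mid\cR_n]=\Sigma_n:=\varrho(\psi_\theta)+\sum_{l=2}^n\psi_\theta(S_{1l}).
\end{equation}
By \eqref{eq:logit} and \eqref{eq:tiltpath}, $\psi_\theta(t)=\kappa(t)e^{-2\theta\kappa(t)+o(\theta)}$, uniformly in $t$. For $\tau\in(t_0,1)$, the measure $\varrho$ charges a compact subinterval of $(0,\tau)$. Hence
\begin{equation}\label{eq:ratio}
 \sup_{[\tau,1]}\psi_\theta\big/\varrho(\psi_\theta)\longrightarrow0\qquad(\theta\to\infty).
\end{equation}

\emph{2. Exchange of two replicas.}
Let $f$ be a Borel function with $|f|\le1$ that vanishes on $[0,\tau]$. Write $f_l=f(S_{1l})$ and $\psi_l=\psi_\theta(S_{1l})$. Exchange replicas $n+1$ and $n+2$, and apply \eqref{eq:weights} with $n+1$ in place of $n$. This gives
\[
 (n+1)\E[\psi_{n+1}f_{n+2}\mid\cR_n]=\E[f_{n+1}(\Sigma_n+\psi_{n+1})\mid\cR_n].
\]
Using the definition of $\fd_{n+1}$ and \eqref{eq:weights} once more, we obtain
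\[
 \E[\psi_{n+1}\,\fd_{n+1}(f)\mid\cR_n]=\frac{\Sigma_n}n\,\fd_n(f).
\]
If $S_{1,n+1}=0$, then $\psi_{n+1}=0$. If $0<S_{1,n+1}<\tau$, then $\fd_{n+1}(f)=0$ by Lemma~\ref{lem:above}. Always, $|\fd_{n+1}(f)|\le2(n+1)$ and $\Sigma_n\ge\varrho(\psi_\theta)$. So \eqref{eq:ratio} gives $\fd_n(f)=0$. A countable family of choices of $\tau$ and $f$ shows that $\fd_n$ vanishes on $(t_0,1]$ almost surely.

\emph{3. The remaining mass.}
Apply Lemma~\ref{lem:stein} with $n=1$ and $g=\tanh$. Site symmetry gives $\E[\sigma^1\sigma^2\mid R_{12}]=R_{12}$, so
\[
 \E[(Z_1-h)\tanh Z_1]=\kappa(1)-\int t\kappa(t)\,\varrho(dt).
\]
On the other hand, \eqref{eq:hess} and \eqref{eq:contact} give $\E V(t,Z_t)+\alpha(t)\E u(t,Z_t)^2=1-\int_{(t,1]}s\,\mu(ds)$. By \eqref{eq:ito}, the same formula for $\E[(Z_1-h)\tanh Z_1]$ holds with $\mu$ in place of $\varrho$. Therefore $\fd_1=\varrho-\mu$ annihilates $(t_0-t)\kappa(t)$. Since $\fd_1$ vanishes on $(t_0,1]$ and $\varrho((0,t_0))=0$, it follows that $\mu((0,t_0))=0$.

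Consequently $\fd_n$ is supported on $\{0,t_0\}$. It annihilates the constant function and $\kappa$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:array}]
In every subsequential limit, $S$ is exchangeable, nonnegative and ultrametric. It satisfies the Ghirlanda--Guerra identities with marginal $\mu$. These properties characterize the law of $\mathcal U$ \cite[Section~2.4]{PanBook}. This settles the case that is not symmetric.

In the symmetric case, each finite submatrix of $R$ has the form $(e_je_lS_{jl})$, since it lies in $\mathcal D_n$. Flipping any replica preserves the law of $R$ and does not change $S$. Averaging over all flips shows that the $e_j$ may be taken to be independent fair signs, independent of $S$. All subsequential limits agree, so the full sequence converges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quenched}]
We argue as in \cite[Section~8]{AP}. A product of Gibbs averages of continuous cylinder functions is a single Gibbs average over disjoint groups of replicas. Its expectation converges by Theorem~\ref{thm:array}. By the Stone--Weierstrass theorem, such products determine convergence in distribution of the conditional laws. Theorem~\ref{thm:gg} with $n=2$ and $n=3$ gives, in the limit,
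\[
 \E\,\psi(S_{12})\psi(S_{34})=\tfrac23\mu(\psi)^2+\tfrac13\mu(\psi^2).
\]
Subtracting $\mu(\psi)^2$ gives the variance.
\end{proof}

\end{document}
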